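\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\mm}{\mathfrak m}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Douglas flow]{Douglas flow\\ or\\ a smooth gradient flow for the Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Struwe proposed the heat flow for half-harmonic maps into a closed curve $\Gamma\subset\R^n$ as a gradient flow for Plateau's problem and asked whether it preserves monotonicity of the boundary parametrization. We show that this fails for every smooth Jordan curve. We then show that multiplying the velocity by the speed of the parametrization removes this defect, and all bubbling with it. For every smooth Jordan curve the new flow deforms any diffeomorphism $S^1\to\Gamma$ smoothly and for all time through diffeomorphisms, and it subconverges to solutions of the classical Plateau problem. If one limit has no boundary branch point, the whole flow converges smoothly, although $\Gamma$ need not be analytic. Weak solutions exist for all rectifiable curves and are unique for curves of class $C^1$. As an application we identify the type numbers of non-degenerate minimal discs in the uniform topology of Morse--Tompkins.
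\end{abstract}

\maketitle

\section{Background and results}

\subsection{The Plateau flow and the Plateau boundary condition}
Let $\Gamma\subset\R^n$, $n\ge2$, be an oriented rectifiable Jordan curve, scaled to have length $2\pi$, and let $\gamma\colon\R/2\pi\Z\to\Gamma$ be its parametrization by arc-length. Let $B$ be the unit disc, with polar coordinates $(r,\phi)$. We identify a map $u$ on $S^1=\partial B$ with its harmonic extension and let
\[
 E(u)=\frac12\int_B|\nabla u|^2dz .
\]
The \emph{Plateau class} $\CC(\Gamma)$ consists of the maps $u=\gamma\circ\theta$ of finite energy for which $\theta\colon\R\to\R$ is continuous and non-decreasing, with $\theta(\phi+2\pi)=\theta(\phi)+2\pi$. A solution of Plateau's problem, or \emph{minimal disc}, is a map $u\in\CC(\Gamma)$ which is conformal in $B$. Branch points are allowed.

Following Wettstein \cite{Wettstein}, Struwe \cite{Struwe-2024} studied the heat flow for half-harmonic maps. For a smooth curve $\Gamma$ as target this is the \emph{Plateau flow}
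\begin{equation}\label{plateau}
 u_t+d\pi_\Gamma(u)u_r=0\ \hbox{ on }S^1\times[0,\infty[,
\end{equation}
where $d\pi_\Gamma(p)$ is the orthogonal projection onto $T_p\Gamma$. He obtained a global weak solution which is smooth except at finitely many points where minimal surfaces bubble off. Wright \cite{Wright} has since enlarged the uniqueness class, and Rupflin--Struwe--Wright \cite{RSW} have extended the theory to domains of general topological type. Bubbling in infinite time, for maps from the line to the circle, was found by Sire--Wei--Zheng \cite{SWZ}.

In these works the limit surfaces are not known to parametrize $\Gamma$ monotonically, so they solve only a variant of Plateau's problem. The earlier flow of Chang--Liu \cite{Chang-Liu} does stay in $\CC(\Gamma)$, but it imposes monotonicity as a constraint in a variational inequality, and its solutions are only known to be of class $H^2$. In \cite[Sections 1.5, 1.6]{Struwe-2024} Struwe singles out preservation of monotonicity as the issue which decides whether \eqref{plateau} is the canonical gradient flow for the Plateau problem. He leaves it open even for convex planar curves. The answer is always negative.

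\begin{theorem}\label{thm1.1}
Let $\Gamma\subset\R^n$ be any smooth Jordan curve and let $\eps>0$. There is a smooth diffeomorphism $u_0\in\CC(\Gamma)$ with $E(u_0)<\inf_{\CC(\Gamma)}E+\eps$ such that the solution of \eqref{plateau} with data $u_0$ is smooth up to a time $t_0<\eps$ at which $u(t_0)$ is not weakly monotone.
\end{theorem}

Our main purpose is to show that a flow with the desired properties nevertheless exists. It is given by the equation
\begin{equation}\label{douglas}
 u_t+|u_\phi|\,d\pi_\Gamma(u)u_r=0\ \hbox{ on }S^1\times[0,\infty[,\qquad u|_{t=0}=u_0 .
\end{equation}

\subsection{Energy}
For $u=\gamma\circ\theta\in\CC(\Gamma)$ let $x(a)=\min\{\phi;\ \theta(\phi)=a\}$. We call $x$ the \emph{inverse} of $u$. It is strictly increasing, may have jumps, and satisfies $x(a+2\pi)=x(a)+2\pi$. Like $\theta$, it is determined by $u$ up to a constant in $2\pi\Z$. We write $E(x)$ for $E(u)$. With
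\[
 K(a,b)=\gamma'(a)\cdot\gamma'(b),\qquad G(h)=-\frac1\pi\log|2\sin(h/2)|,
\]
for $\Gamma$ of class $C^1$ there holds
\begin{equation}\label{J}
 E(x)=\frac12\int_0^{2\pi}\!\!\int_0^{2\pi}K(a,b)\,G(x(a)-x(b))\,da\,db;
\end{equation}
see Lemma \ref{variation}. In terms of $x$, equation \eqref{douglas} becomes
\begin{equation}\label{lagrange}
 x_t(a)=F(x)(a):=\frac1{2\pi}\,\pv\int_0^{2\pi}K(a,b)\cot\frac{x(a)-x(b)}2\,db ,
\end{equation}
which is the gradient flow of \eqref{J} in $L^2(\Gamma)$. Thus \eqref{plateau} moves the image of each point of $S^1$ along $\Gamma$, while \eqref{douglas} moves the pre-image of each point of $\Gamma$ along $S^1$.

The equation $F(x)=0$ and the functional \eqref{J} are those with which Douglas first attacked Plateau's problem in 1927--28. Because $K$ changes sign, he replaced \eqref{J} by the functional used in \cite{Douglas}; see Gray--Micallef \cite{Gray-Micallef}. We therefore call \eqref{douglas} the \emph{Douglas flow}.

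\subsection{Results}
Our main result is the following.

\begin{theorem}\label{thm1.2}
Let $\Gamma\subset\R^n$ be any smooth Jordan curve, and let $u_0\in\CC(\Gamma)$ be a smooth diffeomorphism $S^1\to\Gamma$.

i) There is a unique smooth solution $u$ of \eqref{douglas}, defined for all $t\ge0$. Its energy is non-increasing and each $u(t)\colon S^1\to\Gamma$ is a diffeomorphism. With a constant $C=C(\Gamma,u_0)$ we have
\[
 C^{-1}e^{-Ct}\le|u_\phi|\le C\ \hbox{ on }S^1\times[0,\infty[.
\]

ii) Every sequence $t_j\to\infty$ has a subsequence along which $u(t_j)$ converges to a minimal disc $u_\infty\in\CC(\Gamma)$, uniformly and strongly in $H^1(B)$.

iii) If one such limit $u_\infty$ has no branch point on $\partial B$, then $u(t)\to u_\infty$ in $C^\infty(\bar B)$ as $t\to\infty$. This is the case for all $u_0$ if $\Gamma$ lies on the boundary of a strictly convex body.
\end{theorem}

In particular, no bubbles form in finite or infinite time, although no three-point condition is imposed. In iii) the limit may be degenerate and may have interior branch points. We do not know whether the limit is unique when all limits are branched at the boundary.

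The flow extends to rough curves and arbitrary data in the Plateau class.

\begin{theorem}\label{thm1.3}
Let $\Gamma\subset\R^n$ be a rectifiable Jordan curve and let $u_0\in\CC(\Gamma)$.

i) There is a global weak solution $u(t)\in\CC(\Gamma)$ of \eqref{douglas}, as in Definition \ref{weak}, with $E(u(t))\le E(u_0)$, such that for every sequence $t_j\to\infty$ a subsequence of $(u(t_j))$ converges uniformly to a minimal disc.

ii) If $\Gamma$ is of class $C^1$, the weak solution is unique and depends continuously on $u_0$. Its energy is continuous and non-increasing, and the convergence in i) is strong in $H^1(B)$.

iii) If $\Gamma$ is smooth, then $|u_\phi|\le C(1+t^{-1/2})$. If, moreover, one limit $u_\infty$ has no branch point on $\partial B$, then $u(t)$ is a smooth diffeomorphism $S^1\to\Gamma$ for all large $t$, and $u(t)\to u_\infty$ in $C^\infty(\bar B)$.
\end{theorem}

\subsection{Applications to Morse theory}
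One reason to look for a gradient flow is the study of unstable minimal surfaces. Morse--Tompkins \cite{Morse-Tompkins} and Shiffman \cite{Shiffman} worked in the \emph{uniform} topology on $\CC(\Gamma)$, in which $E$ is only lower semi-continuous; see \cite{BMS} for a modern account. Tromba \cite{Tromba} objected that one could not tell whether a non-degenerate minimal disc is a critical point at all in their topological sense; compare \cite[Section 1.5]{Struwe-2024}. Struwe \cite{Struwe-1984}, \cite{Struwe-1988} then proved the Morse inequalities by using instead the \emph{strong} topology of $C^0(\bar B)\cap H^1(B)$. The Douglas flow shows that the two settings are equivalent.

Let $\mm=\mathrm{span}\{1,\cos\phi,\sin\phi\}$ be the Lie algebra of the M\"obius group, and set
\[
 X=\Big\{\gamma\circ\theta\in\CC(\Gamma);\ \int_{S^1}(\theta-\phi)\eta\,d\phi=0\hbox{ for all }\eta\in\mm\Big\},\quad X_c=\{u\in X;\ E(u)\le c\}.
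\]
By existence and uniqueness of the conformal barycenter \cite{Douady-Earle}, each M\"obius orbit meets $X$ exactly once. The \emph{critical groups} of a minimal disc $u\in X$ of energy $c$ are the singular homology groups $C_q(u)=H_q(X_c,X_c\setminus\{u\})$, with coefficients in a field $\mathbb F$. For smooth $\Gamma$ we call $u$ \emph{non-degenerate} if it has no boundary branch point and the kernel of the second variation of $E$ consists of the infinitesimal M\"obius transformations.

\begin{theorem}\label{thm1.4}
Let $\Gamma\subset\R^n$ be a Jordan curve of class $C^1$.

i) For each $c$ the identity from $X_c$ with the strong topology to $X_c$ with the uniform topology is a homotopy equivalence. The critical groups of any minimal disc are the same in both topologies.

ii) If $X$ contains only finitely many minimal discs, and if the numbers $m_q=\sum_u\dim C_q(u)$ are finite, then $\sum_{i=0}^q(-1)^{q-i}m_i\ge(-1)^q$ for all $q\ge0$.

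iii) If $\Gamma$ is smooth and $u$ is non-degenerate of Morse index $j$, then in the uniform topology $C_j(u)\cong\mathbb F$, and $C_q(u)=0$ for $q\ne j$.
\end{theorem}

Part iii) answers Tromba's objection. Suppose a uniform neighborhood of $u$ in $X_c$ could be deformed so that $u$ is displaced and every displaced point loses energy. Then, by excision, all $C_q(u)$ would vanish.

\subsection{Key features of the proof and related flow equations}
With $\rho=|u_\phi|$, equation \eqref{douglas} implies the continuity equation
\[
 \rho_t+(u_r\cdot u_\phi)_\phi=0 .
\]
Up to a constant factor the flux is the imaginary part of the Hopf differential, and so it is orthogonal to $\mm$. Hence the center of mass of $\rho\,d\phi$ is conserved, and the Courant--Lebesgue lemma gives a modulus of continuity for all time. This is just enough to control the curvature terms in a maximum principle for $\rho$. Two further facts are visible in \eqref{J}. First, $K$ is positive near the diagonal, so that $E$ is convex in $x$ up to a quadratic error once concentration is excluded. Second, $\Gamma$ enters only through the coefficient $K$, so that $E$ is an analytic function of $x$ even if $\Gamma$ is not analytic.

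If $K$ is replaced by $1$, then \eqref{lagrange} becomes Dyson's equation $\rho_t+(\rho H\rho)_\phi=0$, with $H$ the Hilbert transform, and we borrow several ideas from its theory. Global regularity for positive data on the line is due to Castro--C\'ordoba \cite{Castro-Cordoba}. Its structure as a Wasserstein gradient flow in the sense of \cite{JKO}, \cite{AGS}, with an energy that is displacement convex in the sense of McCann \cite{McCann}, was exploited in \cite{CFP}, \cite{FV}. For the $H^{1/2}$-estimate see \cite{GGL}, and for eventual positivity see \cite{Pesce}. Our Lipschitz bound uses a nonlinear lower bound for the half-Laplacian as in Constantin--Vicol \cite{Constantin-Vicol}, and Proposition \ref{positivity} adapts the two-point method of \cite{KNV}, \cite{Kiselev}. Linear deformations of the boundary parameter, and a sign condition on $K$ near the diagonal, go back to the early work \cite{Morse-Tompkins}, \cite{Shiffman} on unstable minimal surfaces. The final step of the convergence proof is Simon's \cite{Simon}.

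\subsection{Outline}
Section \ref{Energy} contains the conservation law, and Section \ref{Monotonicity} the proof of Theorem \ref{thm1.1}. The pointwise bounds of Section \ref{Estimate} and the $L^2$-bounds of Section \ref{Higher} give global smooth solutions. Weak solutions are constructed in Section \ref{Weak} and shown to be unique in Section \ref{Uniqueness}. Section \ref{Asymptotics} completes the proofs of Theorems \ref{thm1.2} and \ref{thm1.3}, and Theorem \ref{thm1.4} is proved in Section \ref{Morse}.

\subsection{Notation}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(0,2\pi)$, and $\|\cdot\|_s$ for the norm of $H^s(S^1)$. The Hilbert transform is $Hf=-\pv\ G'*f$, and
\[
 \Lambda f(\phi)=Hf_\phi(\phi)=\pv\int_{S^1}(f(\phi)-f(\psi))k(\phi-\psi)\,d\psi,
\]
where
\[
 k(h)=G''(h)=\frac1{4\pi\sin^2(h/2)}\ge\frac1{\pi h^2}.
\]
Thus $u_r=\Lambda u$ on $S^1$. For smooth $u=\gamma\circ\theta$ we let
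\[
 \rho=\theta_\phi,\qquad\tau=\gamma'(\theta),\qquad W=W[u]=\tau\cdot\Lambda u=\tau\cdot H(\rho\tau).
\]
Then \eqref{plateau} reads $\theta_t=-W$, and for $\rho>0$ equation \eqref{douglas} reads
\begin{equation}\label{euler}
 \theta_t=-\rho W,\qquad\hbox{whence}\quad\rho_t+(\rho W)_\phi=0 .
\end{equation}
Differentiating $\theta(x(a,t),t)=a$ gives $x_t=W\circ x$, which is \eqref{lagrange}.

Regularity of $\Gamma$ always means regularity of $\gamma$. If $\Gamma$ is of class $C^1$, we fix $0<\delta<1$ such that
\begin{equation}\label{delta}
 K(a,b)\ge1/2\ \hbox{ for }|a-b|\le\delta .
\end{equation}

\section{The energy and a conservation law}\label{Energy}
In this section $\Gamma$ is only assumed to be rectifiable. For $\eta\in C^\infty(S^1)$ let
\begin{equation}\label{D}
 D(x;\eta)=\frac12\iint K(a,b)\,G'(x(a)-x(b))\big(\eta(x(a))-\eta(x(b))\big)\,da\,db .
\end{equation}
The function $G'(\phi-\psi)(\eta(\phi)-\eta(\psi))$ is smooth on the torus. Therefore $D(x;\eta)$ is continuous with respect to $x\in L^2$.

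\begin{lemma}\label{variation}
Let $u\in\CC(\Gamma)$ have inverse $x$.

i) For small $|s|$ the function $x+s\,\eta\circ x$ is the inverse of an element of $\CC(\Gamma)$, and $\frac d{ds}\big|_{s=0}E(x+s\,\eta\circ x)=D(x;\eta)$.

ii) We have $D(x;\eta)=0$ for $\eta\in\mm$. Moreover, $D(x;\eta)=0$ for all $\eta$ if and only if $u$ is a minimal disc.

iii) If $\Gamma$ is of class $C^1$, then \eqref{J} holds. It holds for any continuous monotone parametrization if we allow the value $+\infty$.
\end{lemma}

\begin{proof}
Let $c_j=\int e^{-ijx(a)}\gamma'(a)\,da=\int_{S^1}e^{-ij\phi}du=2\pi ij\,\hat u(j)$. For $1/2\le r<1$ set
\[
 G_r(h)=\frac1\pi\sum_{j\ge1}\frac{r^j}j\cos jh=-\frac1{2\pi}\log\big((1-r)^2+4r\sin^2(h/2)\big).
\]
Then
\begin{equation}\label{abel}
 E(u)=\frac1{2\pi}\sum_{j\ge1}\frac{|c_j|^2}j=\lim_{r\uparrow1}\frac12\iint K(a,b)\,G_r(x(a)-x(b))\,da\,db .
\end{equation}

i) Let $f=\id+s\eta$. The functions $G_r(f(\phi)-f(\psi))-G_r(\phi-\psi)$ are bounded uniformly in $r$. Off the diagonal they converge to $G(f(\phi)-f(\psi))-G(\phi-\psi)$, which is smooth in $(s,\phi,\psi)$. We may thus pass to the limit in the expression for $E(f\circ x)-E(x)$ given by \eqref{abel} and then differentiate in $s$.

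ii) Clearly $D(x;1)=0$. With $p=e^{-i\phi}$, $q=e^{-i\psi}$ and $l\ge1$ we have
\[
 G'(\phi-\psi)(p^l-q^l)=\frac i{2\pi}\Big(p^l+q^l+2\sum_{j=1}^{l-1}p^jq^{l-j}\Big).
\]
Since $c_0=0$, it follows that $D(x;e^{-il\phi})=\frac i{2\pi}\sum_{j=1}^{l-1}c_j\cdot c_{l-j}$. The sum is empty for $l=1$. In general it is the coefficient of $z^l$ in $-4\pi^2z^2u_z\cdot u_z$, because $2\pi i\,zu_z=\sum_{j\ge1}c_jz^j$. Conformality means $u_z\cdot u_z=0$, and the claim follows.

iii) Where $a-b$ has distance at least $\delta$ from $2\pi\Z$, the difference $x(a)-x(b)$ stays away from $2\pi\Z$ by uniform continuity of $\theta$. There $G_r\to G$ uniformly. On the remaining set we use \eqref{delta} and the monotone convergence $G_r+\frac1{2\pi}\log r\uparrow G$.
\end{proof}

Define the center of mass
\[
 \beta(u)=\beta(x)=\frac1{2\pi}\int_0^{2\pi}e^{ix(a)}da=\frac1{2\pi}\int_{S^1}e^{i\phi}d\theta .
\]
Since $d\theta$ has no atoms, $|\beta(u)|<1$. Integrating by parts we see that $X$ is given by the conditions $\beta(x)=0$ and $\int(x(a)-a)\,da=0$. For $E_0<\infty$ and $\beta_0<1$ let
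\[
 \KK=\KK(E_0,\beta_0)=\{u\in\CC(\Gamma);\ E(u)\le E_0,\ |\beta(u)|\le\beta_0\}.
\]

\begin{lemma}\label{CL}
There is a non-decreasing function $\omega\le2\pi$ with $\omega(0+)=0$, depending only on $\Gamma$, $E_0$ and $\beta_0$, such that $|\theta(\phi+h)-\theta(\phi)|\le\omega(|h|)$ for all $u\in\KK$ and $|h|\le2\pi$. In particular, $\KK$ is compact in the uniform topology.
\end{lemma}

\begin{proof}
Let $z_0\in\partial B$ and let $R>0$ be small. By the Courant--Lebesgue lemma (compare \cite[(3.9)]{Struwe-2024}) there is $R'\in[R^2,R]$ such that the values of $u$ at the end-points of the arc $I=\partial B\cap B_{R'}(z_0)$ differ by at most $C(E_0/|\log R|)^{1/2}$. As $\gamma$ is a homeomorphism, the mass of $I$ with respect to $d\theta$ is either at most $\eps(R)$ or at least $2\pi-\eps(R)$, where $\eps(R)\to0$ as $R\to0$, uniformly on $\KK$. In the second case $|\beta(u)|\ge1-R-\eps(R)/\pi$, which is impossible for small $R$. Compactness follows from the Arzel\`a--Ascoli theorem and lower semi-continuity of $E$.
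\end{proof}

Computing the area between two graphs in two ways, we have $\|\theta_1-\theta_2\|_{L^1}=\|x_1-x_2\|_{L^1}$. Monotone functions which converge in $L^1_{loc}$ to a continuous limit converge locally uniformly. Hence on $\CC(\Gamma)$ \emph{uniform convergence of $\theta$ is equivalent to $L^2$-convergence of $x$}. Strong convergence is equivalent to uniform convergence together with convergence of the energy.

If $\Gamma$ is of class $C^1$, for given $\KK$ we fix $0<\sigma<1$ with $\omega(\sigma)<\delta$. Then
\begin{equation}\label{sigma}
 x(a+\delta)-x(a)\ge\sigma\ \hbox{ for all }a\in\R,\ u\in\KK .
\end{equation}

\begin{definition}\label{weak}
A family $u(t)\in\CC(\Gamma)$, $t\ge0$, of bounded energy with $u(0)=u_0$ is a \emph{weak solution} of \eqref{douglas} if it has inverses $x\in H^1_{loc}([0,\infty[;L^2)$ such that for almost every $t$
\begin{equation}\label{weakeq}
 \langle x_t,\eta\circ x\rangle=-D(x;\eta)\ \hbox{ for all }\eta\in C^\infty(S^1).
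\end{equation}
\end{definition}

A smooth solution with $\rho>0$ satisfies \eqref{weakeq}, by \eqref{lagrange} and since $G'$ is odd. It also satisfies the energy identity
\begin{equation}\label{energyid}
 \frac d{dt}E(u)=\int_{S^1}u_r\cdot u_t\,d\phi=-\int_{S^1}\rho W^2d\phi=-\|x_t\|^2 .
\end{equation}
Choosing $\eta\in\mm$ in \eqref{weakeq} and using Lemma \ref{variation}.ii), we obtain the conservation law on which everything else rests.

\begin{lemma}\label{conservation}
Along any solution of \eqref{weakeq} the quantities $\beta(x)$ and $\int(x(a)-a)\,da$ are constant. In particular, a solution of bounded energy remains in a fixed set $\KK$.
\end{lemma}

Finally, we need to approximate by diffeomorphisms.

\begin{lemma}\label{approx}
Let $\Gamma$ be of class $C^1$. Then $\theta-\id$ is bounded in $\dot H^{1/2}(S^1)$, uniformly for $u\in\KK$. Conversely, a bound for this semi-norm implies a bound for $E(\gamma\circ\theta)$. Every $u\in\CC(\Gamma)$ is the strong limit of maps $\gamma\circ\theta_j$ with $\theta_j$ smooth and $\theta_j'>0$.
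\end{lemma}

\begin{proof}
We have $E(u)=\frac14\iint|u(\phi)-u(\psi)|^2k(\phi-\psi)\,d\phi\,d\psi$ and $|u(\phi)-u(\psi)|\le|\theta(\phi)-\theta(\psi)|$. By \eqref{delta} also $|\theta(\phi)-\theta(\psi)|\le2|u(\phi)-u(\psi)|$ for $|\phi-\psi|\le\sigma$. This gives the first two claims. Let $\theta_j-\id$ be the convolution of $\theta-\id$ with the Poisson kernel of radius $r_j\uparrow1$. Then $\theta_j'>0$, and $\theta_j-\theta\to0$ uniformly and in $H^{1/2}$. Vitali's convergence theorem gives $E(\gamma\circ\theta_j)\to E(u)$.
\end{proof}

\section{Loss of monotonicity}\label{Monotonicity}
The energy is M\"obius invariant, but the sign of $W_\phi$ at a zero of $\rho$ is not. This is the reason for Theorem \ref{thm1.1}.

We use two facts about \eqref{plateau} from \cite[Proposition 5.5, Section 6, Theorem 7.1]{Struwe-2024}. Smooth data give a solution which is smooth on some interval $[0,T]$. If smooth data converge in $H^1(B)$ to a smooth limit, then the solutions are smooth on a common time interval, and a subsequence converges smoothly for $t>0$ to the solution with the limit data.

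\begin{proof}[Proof of Theorem \ref{thm1.1}]
By Lemma \ref{approx} there is a smooth diffeomorphism $v\in\CC(\Gamma)$ with $E(v)<\inf E+\eps$. Choose $\zeta\in C_c^\infty(]-1,1[)$ with $\zeta(0)=0$ and $\zeta'\ge\zeta'(0)=-1$. For small $R>0$ let
\[
 w(\phi)=v\big(\phi+R\zeta(\phi/R)\big),\quad|\phi|\le\pi .
\]
Then $w\in\CC(\Gamma)$ is smooth, $w(0)=v(0)$ and $w_\phi(0)=0$. As $R\to0$ we have $w\to v$ in $H^1(S^1)$. Moreover, $R^{-1}(w-v)(Rs)\to v_\phi(0)\zeta(s)$ in $C^2$, and therefore
\[
 W[w](0)\to W[v](0)-\frac{|v_\phi(0)|}\pi\,\pv\int\frac{\zeta(s)}{s^2}\,ds .
\]
After adding a small bump to $\zeta$ outside its support, if necessary, this limit is not zero. Fix $R$ such that $E(w)<\inf E+\eps$ and $W[w](0)\ne0$.

For $\lambda\in\R$ let $\Phi$ be the M\"obius transformation of $S^1$ given by $s\mapsto s/(1-\lambda s)$ in the coordinate $s=\tan(\phi/2)$. In the coordinate $\phi$ it satisfies $\Phi(0)=0$, $\Phi'(0)=1$, $\Phi''(0)=\lambda$. By conformal invariance $E(w\circ\Phi)=E(w)$ and $W[w\circ\Phi]=\Phi'\,W[w]\circ\Phi$. Hence
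\[
 \partial_\phi W[w\circ\Phi](0)=\partial_\phi W[w](0)+\lambda W[w](0)>0
\]
for a suitable $\lambda$. The solution of $\theta_t=-W$ with data $w\circ\Phi$ then has $\rho(0,0)=0$ and $\rho_t(0,0)<0$. Thus $\rho(0,t)<0$ for all small $t>0$.

Now approximate $w\circ\Phi$ by diffeomorphisms as in Lemma \ref{approx}. By the facts quoted above, for small $t_0>0$ one of these has energy less than $\inf E+\eps$ and evolves smoothly to a map with $\rho(0,t_0)<0$. Since $\int\rho\,d\phi=2\pi$, the function $\rho(\cdot,t_0)$ changes sign.
\end{proof}

\section{A regularity estimate}\label{Estimate}
In this section and the next, $\Gamma$ is smooth. We split
\begin{equation}\label{split}
 W=H\rho+S,\qquad S=\tau\cdot[H,\tau]\rho,
\end{equation}
where $[H,g]f=H(gf)-gHf$. Differentiating $W=\tau\cdot\Lambda u$ and abbreviating
\[
 K=K(\theta(\phi),\theta(\psi)),\qquad A=\gamma''(\theta(\phi))\cdot(u(\phi)-u(\psi)),
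\]
we find
\begin{equation}\label{Wphi}
 W_\phi(\phi)=\pv\int_{S^1}\big(\rho(\phi)-K\rho(\psi)+A\rho(\phi)\big)k(\phi-\psi)\,d\psi .
\end{equation}
Subtracting $\Lambda\rho$ gives $S_\phi=\int((1-K)\rho(\psi)+A\rho(\phi))k(\phi-\psi)\,d\psi$. Since $1-K=\frac12|\tau(\phi)-\tau(\psi)|^2$ and $\gamma''\cdot\gamma'=0$, there holds $|1-K|+|A|\le C|\theta(\phi)-\theta(\psi)|^2$. So if $0\le\rho\le M$ and if $\theta$ has the modulus of continuity $\omega\le2\pi$, the substitution $s=M|\phi-\psi|$ yields
\begin{equation}\label{error}
 \int_{S^1}(|1-K|+|A|)\,k(\phi-\psi)\,d\psi\le CM\mu(M),\qquad|S_\phi|\le CM^2\mu(M),
\end{equation}
where $C=C(\Gamma)$ and
\[
 \mu(M)=\int_0^\infty\min\{s,\omega(s/M)\}^2\frac{ds}{s^2}\le4\pi .
\]
If $\omega(0+)=0$, then $\mu(M)\to0$ as $M\to\infty$ by dominated convergence.

For the rest of this section let $\theta$ be a smooth solution of \eqref{euler} with $\rho>0$ on $[0,T[$ and with $u_0\in\KK=\KK(E_0,\beta_0)$. By \eqref{energyid} and Lemma \ref{conservation} we have $u(t)\in\KK$ for all $t$. Set $M(t)=\max\rho(\cdot,t)\ge1$ and $m(t)=\min\rho(\cdot,t)\le1$. These functions are locally Lipschitz, and for almost every $t$ their derivatives equal $\rho_t$ at any point where the extremum is attained.

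\begin{proposition}\label{lipschitz}
With constants $M_0$ and $C$ depending only on $\Gamma$, $E_0$ and $\beta_0$ there holds
\[
 M(t)\le\max\Big\{M_0,\ \min\big\{M(0),\sqrt{\pi/(2t)}\big\}\Big\},\qquad m(t)\ge m(0)e^{-C(1+t)} .
\]
\end{proposition}

\begin{proof}
At a maximum point $\phi$ of $\rho$, Lemma \ref{CL} gives
\[
 \Lambda\rho(\phi)\ge\frac{M^2}\pi\int_{-1/M}^{1/M}(M-\rho(\phi+h))\,dh\ge\frac{2M^2}\pi\big(1-\omega(1/M)\big).
\]
By \eqref{error} there is $M_0$ such that $W_\phi=\Lambda\rho+S_\phi\ge M^2/\pi$ at this point whenever $M\ge M_0$. Then $M'=-MW_\phi\le-M^3/\pi$, and the first bound follows.

At a minimum point we write \eqref{Wphi} as
\[
 W_\phi=-\int K\,(\rho(\psi)-m)\,k(\phi-\psi)\,d\psi+m\int(1-K+A)\,k(\phi-\psi)\,d\psi .
\]
Since $K\ge0$ for $|\phi-\psi|\le\sigma$, the first term is at most $2\pi k(\sigma)$. The second is at most $CM$ by \eqref{error}. Thus $m'=-mW_\phi\ge-C(1+t^{-1/2})m$, and we integrate.
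\end{proof}

The lower bound deteriorates with time. Near a diffeomorphism, however, the flow creates a lower bound which does not depend on $m(0)$.

\begin{proposition}\label{positivity}
For $m_0>0$ there is $\eps_0=\eps_0(\Gamma,E_0,\beta_0,m_0)>0$ with the following property. Let $\theta_*$ be smooth with $\theta_*'\ge3m_0$, and suppose that $|\theta(t)-\theta_*|\le\eps_0$ for $t_0\le t\le t_1$, where $t_0\ge1$. Then $\rho\ge m_0$ for $t_0+1\le t\le t_1$.
\end{proposition}

\begin{proof}
Assume $\eps_0\le m_0/4$. Let $\Omega(\ell)=m_0(\ell+\ell^{3/2})$ and
\[
 g(t)=\max_{\phi\in\R,\ 0\le\ell\le1}\big(\Omega(\ell)-\theta(\phi+\ell,t)+\theta(\phi,t)\big)\ge0 .
\]
The bracket is at most $2\eps_0-m_0\ell$. So $g\le2\eps_0$, and if $g(t)>0$ is attained at $(\phi,\ell)$, then
\[
 0<\ell\le2\eps_0/m_0\le1/2,\qquad g(t)\le\Omega(\ell)\le2m_0\ell .
\]
The first order conditions give $\rho(\phi)=\rho(\phi+\ell)=\Omega'(\ell)\ge m_0$. Let $w=\theta(\cdot+\ell)-\theta$. For $t\ge1$ we have $|S_\phi|\le C$ by \eqref{error} and Proposition \ref{lipschitz}. Hence, for almost every $t$ with $g(t)>0$,
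\begin{equation}\label{gprime}
 g'=\Omega'(\ell)\big(W(\phi+\ell)-W(\phi)\big)\le\Omega'(\ell)\big(\Lambda w(\phi)+C\ell\big).
\end{equation}

The periodic function $w$ attains its minimum $\Omega(\ell)-g$ at $\phi$, so that
\[
 d(h):=w(\phi+h)+w(\phi-h)-2w(\phi)\ge0\ \hbox{ for all }h.
\]
For $0<h\le\ell/2$ we regroup the terms and use the definition of $g$ to obtain
\[
\begin{split}
 d(h)&=\big(\theta(\phi+\ell+h)-\theta(\phi-h)\big)+\big(\theta(\phi+\ell-h)-\theta(\phi+h)\big)-2w(\phi)\\
 &\ge\Omega(\ell+2h)+\Omega(\ell-2h)-2\Omega(\ell)\ge2m_0h^2\ell^{-1/2}.
\end{split}
\]
It follows that $-\Lambda w(\phi)=\int_0^\pi d(h)k(h)\,dh\ge m_0\ell^{1/2}/\pi$. For small $\eps_0$ this is at least twice the term $C\ell$ in \eqref{gprime}. Then $g'\le-c\sqrt g$ with $c=c(m_0)>0$. Since $g(t_0)\le2\eps_0$, for small $\eps_0$ we conclude that $g=0$ on $[t_0+1,t_1]$. This implies $\rho\ge\Omega'(0)=m_0$.
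\end{proof}

\section{Higher regularity and global existence}\label{Higher}
To obtain local existence from the same estimates, we consider the equation
\begin{equation}\label{viscous}
 \theta_t=\eps\theta_{\phi\phi}-\rho W,\qquad0\le\eps\le1 .
\end{equation}
Since $\rho$ has mean value $1$, the norms $\|\rho\|_s$ are bounded from below.

\begin{lemma}\label{sobolev}
Let $\theta$ be a smooth solution of \eqref{viscous} with $0<m\le\rho\le M$. With constants $c,C>0$ depending only on $\Gamma$, $m$, $M$ and the integer $j\ge1$, there holds
\begin{align}
 \frac d{dt}\langle\rho,\Lambda\rho\rangle+c\|\rho\|_1^2&\le C,\label{half}\\
 \frac d{dt}\|\partial_\phi^j\rho\|^2+c\|\rho\|_{j+1/2}^2&\le C\|\rho\|_1^2\|\rho\|_j^2 .\label{integer}
\end{align}
\end{lemma}

\begin{proof}
The $p$-th Fourier coefficient of $[H,g]f$ is $-i\sum_l(\mathrm{sgn}\,p-\mathrm{sgn}\,l)\hat g(p-l)\hat f(l)$. Only terms with $|p-l|=|p|+|l|$ contribute. Thus for integers $i,j\ge0$
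\begin{equation}\label{commutator}
 \|\partial_\phi^j[H,g]\partial_\phi^if\|\le2\|\partial_\phi^{i+j}g\|\sum_l|\hat f(l)|\le C\|\partial_\phi^{i+j}g\|\,\|f\|_{3/4}.
\end{equation}
We also use Moser's estimates \cite[Chapter 13]{Taylor}. For $s\ge0$ they give $\|fg\|_s\le C(\|f\|_{L^\infty}\|g\|_s+\|f\|_s\|g\|_{L^\infty})$ and
\[
 \|u\|_{s+1}+\|\tau\|_{s+1}\le C\|\rho\|_s .
\]
Since $\tau$ is Lipschitz, $[H,\tau]\rho$ is bounded. From \eqref{split} and \eqref{commutator} we then obtain
\begin{equation}\label{Sbound}
 \|S\|_{j+1}\le C\|\rho\|_1\|\rho\|_j .
\end{equation}
Moreover, $\|\Lambda u\|_{L^\infty}\le C\|\rho\|_1$, and $\|\rho\|_{s-1}\|\rho\|_1\le\|\rho\|_0\|\rho\|_s$ for $s\ge1$. Hence
\begin{equation}\label{Wbound}
 \|W\|_s\le C\|\rho\|_s\ \hbox{ for }s\ge1 .
\end{equation}
In the following computations the viscous term has a good sign and is dropped.

To prove \eqref{half}, let $f=\rho_\phi$. The identity $2H(fHf)=(Hf)^2-f^2$ for functions of mean zero gives
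\[
 \langle\Lambda\rho,(\rho H\rho)_\phi\rangle=\int\rho\big((Hf)^2-H(fHf)\big)d\phi=\frac12\int\rho\big(f^2+(Hf)^2\big)d\phi\ge m\|f\|^2 .
\]
By \eqref{error} we have $|S_\phi|\le C$. Also $2\int SfHf\,d\phi=-\langle f,[H,S]f\rangle$. Therefore \eqref{commutator} yields
\[
 |\langle\Lambda\rho,(\rho S)_\phi\rangle|\le C\|\rho\|_1\|\rho\|_{3/4}\le C\|\rho\|_1^{7/4},
\]
and \eqref{half} follows by Young's inequality.

To prove \eqref{integer}, let $f=\partial_\phi^j\rho$. By Leibniz' rule, and integrating the term $Wff_\phi$ by parts, we have
\[
 \frac12\frac d{dt}\|f\|^2\le-\int\rho f\Lambda f\,d\phi+M\|f\|\,\|S\|_{j+1}+C\sum_{i=1}^j\int|f|\,|\partial_\phi^i\rho|\,|\partial_\phi^{j+1-i}W|\,d\phi .
\]
The identity $2f\Lambda f=\Lambda(f^2)+\int(f(\cdot)-f(\psi))^2k(\cdot-\psi)\,d\psi$ shows that
\[
 \int\rho f\Lambda f\,d\phi\ge m\langle f,\Lambda f\rangle+\frac12\int f^2\Lambda\rho\,d\phi .
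\]
By the embedding $H^{1/4}\hookrightarrow L^4$, by \eqref{Wbound}, and by interpolation, the $i$-th term of the sum is at most
\[
 C\|\rho\|_j\|\rho\|_{i+1/4}\|\rho\|_{j-i+5/4}\le C\|\rho\|_j\|\rho\|_1\|\rho\|_{j+1/2}.
\]
The same bound holds for $|\int f^2\Lambda\rho\,d\phi|$, as in the case $i=j$. With \eqref{Sbound} and Young's inequality we obtain \eqref{integer}.
\end{proof}

\begin{proposition}\label{smooth}
Let $\theta$ be as in Lemma \ref{sobolev} on $[0,T[$, where $T<\infty$. Then each norm $\|\rho(t)\|_j$ is bounded on $[0,T[$ in terms of $\Gamma$, $j$, $m$, $M$, $T$ and $\|\rho(0)\|_j$. For $t\ge t_0>0$ it is bounded in terms of $\Gamma$, $j$, $m$, $M$ and $t_0$ alone.
\end{proposition}

\begin{proof}
By \eqref{half} the function $\|\rho\|_1^2$ is integrable on $[0,T[$. The first claim follows from \eqref{integer} and Gronwall's lemma.

Next, $y=\langle\rho,\Lambda\rho\rangle\le C\|\rho\|_1$ satisfies $y'+cy^2\le C$, whence $y\le C(1+1/t)$. So for $t\ge t_0/2$ the integral of $\|\rho\|_1^2$ over $[t-t_0/4,t]$ is bounded. Starting from a suitable time in this interval, \eqref{integer} with $j=1$ bounds $\|\rho(t)\|_1$. For $t\ge t_0/2$, by \eqref{integer} and interpolation, $y=\|\partial_\phi^j\rho\|^2$ then satisfies $y'+cy^{1+1/(2j)}\le C(1+y)$. This gives the second claim.
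\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}.i)]
For $\eps>0$, \eqref{viscous} is a semilinear heat equation for $\theta-\id$. Its nonlinearity is Lipschitz from bounded sets of $H^{j+1}$ to $H^j$ for every $j\ge1$. It therefore has a smooth solution with data $\theta_0$ for as long as $\|\theta-\id\|_2$ stays bounded.

Let $2m\le\theta_0'\le M/2$. While $m\le\rho\le M$, estimate \eqref{integer} with $j=1$ bounds $\|\rho\|_1$, and hence $\|\theta_t\|$, on a time interval independent of $\eps$. On this interval
\[
 \|\rho(t)-\theta_0'\|_{L^\infty}\le C\|\theta(t)-\theta_0\|^{1/4}\|\theta(t)-\theta_0\|_2^{3/4}\le Ct^{1/4}.
\]
So the solution exists and satisfies $m\le\rho\le M$ up to a time independent of $\eps$. By Proposition \ref{smooth} we may let $\eps\to0$ and obtain a local smooth solution of \eqref{euler} with $\rho>0$.

Suppose the maximal time $T$ of existence of such a solution were finite. By Proposition \ref{lipschitz}, $\rho$ is bounded from above and away from zero on $[0,T[$. By Proposition \ref{smooth}, $\theta(t)$ then converges smoothly to a diffeomorphism as $t\uparrow T$, and the solution can be continued. Thus $T=\infty$. The bounds for $|u_\phi|=\rho$ are those of Proposition \ref{lipschitz}. Uniqueness is a special case of the estimate \eqref{contraction} below.
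\end{proof}

\section{Weak solutions}\label{Weak}
For rough curves we use the time discretization of \cite{JKO}, \cite{AGS}. The point to check is that the center of mass is almost conserved.

\begin{proposition}\label{existence}
Let $\Gamma$ be rectifiable. For every $u_0\in\CC(\Gamma)$ there is a weak solution of \eqref{douglas} such that
\begin{equation}\label{energyineq}
 E(u(t))+\frac12\int_0^t\|x_t\|^2dt'\le E(u_0)\ \hbox{ for all }t\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $E_0=E(u_0)$, let $x^0$ be the inverse of $u_0$, and fix $|\beta(x^0)|<\beta_0<1$. Let $\eps>0$ be so small that $|\beta(x^0)|+\eps E_0+\sqrt{2\eps E_0}\le\beta_0$. We define $x^{i+1}$ inductively as a minimizer of
\[
 E(x)+\frac1{2\eps}\|x-x^i\|^2
\]
among the inverses of elements of $\CC(\Gamma)$, and we claim that
\begin{equation}\label{induction}
 E(x^i)\le E_0,\qquad|\beta(x^i)-\beta(x^0)|\le\eps\big(E_0-E(x^i)\big).
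\end{equation}
Assume this for some $i$. Any competitor which does at least as well as $x^i$ satisfies $E(x)\le E_0$ and $|\beta(x)-\beta(x^i)|\le\|x-x^i\|\le\sqrt{2\eps E_0}$. It therefore lies in $\KK=\KK(E_0,\beta_0)$. By Lemma \ref{CL} a minimizer $x^{i+1}$ exists in $\KK$, and
\begin{equation}\label{discrete}
 \|x^{i+1}-x^i\|^2\le2\eps\big(E(x^i)-E(x^{i+1})\big).
\end{equation}
By Lemma \ref{variation}.i),
\begin{equation}\label{EL}
 \langle x^{i+1}-x^i,\eta\circ x^{i+1}\rangle=-\eps D(x^{i+1};\eta)\ \hbox{ for all }\eta\in C^\infty(S^1).
\end{equation}
The right hand side vanishes for $\eta\in\mm$. So the linear term drops out in the Taylor expansion of $\beta(x^i)$ around $x^{i+1}$, and $|\beta(x^{i+1})-\beta(x^i)|\le\frac12\|x^{i+1}-x^i\|^2$. With \eqref{discrete} this proves \eqref{induction} for $i+1$.

By \eqref{discrete} the piecewise affine interpolants of the points $(i\eps,x^i)$ are bounded in $H^1([0,T];L^2)$ for each $T$. The piecewise constant interpolants differ from them by at most $\sqrt{2\eps E_0}$ in $L^2$, and on $[0,T]$ they take values in a fixed compact subset of $L^2$ by Lemma \ref{CL}. Hence, along a sequence $\eps\to0$, both converge in $L^2$, locally uniformly in time, to the inverses $x(t)$ of maps $u(t)\in\KK$, and the time derivatives converge weakly. By continuity of $D$, \eqref{EL} gives \eqref{weakeq}. Summing \eqref{discrete} and using lower semi-continuity, we obtain \eqref{energyineq}.
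\end{proof}

\section{Uniqueness}\label{Uniqueness}
Now let $\Gamma$ be of class $C^1$. If $f\in L^2$ satisfies $D(x;\eta)=\langle f,\eta\circ x\rangle$ for all $\eta$, we write $f=\nabla E(x)$. Since $\xi=(\xi\circ\theta)\circ x$ for any continuous periodic $\xi$, the functions $\eta\circ x$ are dense in $L^2$, and $f$ is unique. A weak solution satisfies $x_t=-\nabla E(x)$ for almost every $t$. If $x_j\to x$ and the gradients $\nabla E(x_j)$ are bounded, then by continuity of $D$ the gradient at $x$ exists, and
\begin{equation}\label{closed}
 \|\nabla E(x)\|\le\liminf_{j\to\infty}\|\nabla E(x_j)\| .
\end{equation}

For a function $\xi$ write $\Delta\xi=\xi(a+h)-\xi(a)$. With $K=K(a,a+h)$, by symmetry \eqref{J} and \eqref{D} become
\begin{equation}\label{ah}
 E(x)=\int_0^\pi\!\!\int_0^{2\pi}K\,G(\Delta x)\,da\,dh,\quad D(x;\eta)=\int_0^\pi\!\!\int_0^{2\pi}K\,G'(\Delta x)\,\Delta(\eta\circ x)\,da\,dh .
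\end{equation}

\begin{lemma}\label{convex}
There is $\lambda=\lambda(\Gamma,E_0,\beta_0)>0$ such that for all inverses $x,y$ of elements of $\KK(E_0,\beta_0)$ for which $\nabla E(x)$ exists, there holds
\[
 E(y)\ge E(x)+\langle\nabla E(x),y-x\rangle-\frac\lambda2\|y-x\|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{sigma}, $\Delta x$ and $\Delta y$ lie in $]0,2\pi-\sigma]$ for $0<h\le\pi$, and in $[\sigma,2\pi-\sigma]$ for $\delta\le h\le\pi$. The function $G$ is convex on $]0,2\pi[$, and $K\ge0$ for $h\le\delta$. Hence for all $(a,h)$
\[
 K\,G(\Delta y)-K\,G(\Delta x)\ge K\,G'(\Delta x)(\Delta y-\Delta x)-k(\sigma)(\Delta y-\Delta x)^2 .
\]
It thus suffices to show that
\begin{equation}\label{fatou}
 \iint K\,G'(\Delta x)(\Delta y-\Delta x)\,da\,dh\ge\langle\nabla E(x),y-x\rangle .
\end{equation}

Let $\theta$ belong to $x$. The function $T=y\circ\theta$ is non-decreasing, $T-\id$ is periodic, and $T\circ x=y$. Let $T_j$ be mollifications of $T$ with non-negative kernels, and set $y_j=T_j\circ x$. Since $x$ is injective and $T$ has at most countably many jumps, $y_j\to y$ almost everywhere and boundedly on $[0,2\pi]$. Choosing $\eta=T_j-\id$ in \eqref{ah}, we see that \eqref{fatou} holds with equality for $y_j$ in place of $y$.

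The corresponding integrands are uniformly bounded for $h\ge\delta$. For $h\le\delta$ they are uniformly bounded from above, because $K\ge0$ and $0\le\Delta y_j\le2\pi$, while $G'(s)\le C$ and $|sG'(s)|\le C$ on $]0,2\pi-\sigma]$. Fatou's lemma now gives \eqref{fatou}.
\end{proof}

If both gradients exist, we may exchange $x$ and $y$ in Lemma \ref{convex} to obtain
\begin{gather}
 \langle\nabla E(x)-\nabla E(y),x-y\rangle\ge-\lambda\|x-y\|^2,\label{monotone}\\
 |E(x)-E(y)|\le\big(\|\nabla E(x)\|+\|\nabla E(y)\|+\lambda\|x-y\|\big)\|x-y\| .\label{Econt}
\end{gather}

\begin{theorem}\label{semiflow}
The weak solution $u(t)=:\Psi_t(u_0)$ is unique, and for $s\le t$ it satisfies
\begin{equation}\label{dissipation}
 E(u(t))+\frac12\int_s^t\|x_t\|^2dt'\le E(u(s)).
\end{equation}
For each set $\KK$ the map $\Psi\colon\KK\times[0,\infty[\to\KK$ is continuous in the uniform topology and also in the strong topology. On $\KK\times]0,\infty[$ it is continuous from the uniform to the strong topology.
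\end{theorem}

\begin{proof}
By Lemma \ref{conservation} any two weak solutions lie in a common set $\KK$. For their inverses, \eqref{monotone} gives
\begin{equation}\label{contraction}
 \|x(t)-y(t)\|\le e^{\lambda(t-s)}\|x(s)-y(s)\|,\quad s\le t .
\end{equation}
This proves uniqueness. In particular, on $[s,\infty[$ the solution agrees with the one which Proposition \ref{existence} provides for the data $u(s)$, and \eqref{dissipation} follows. Together, \eqref{dissipation} and \eqref{contraction} give continuity in the uniform topology.

Comparing $x$ with its time translates in \eqref{contraction}, we find $\|x_t(t)\|\le e^{\lambda(t-s)}\|x_t(s)\|$ for almost all $s<t$. We average over $s$ and use \eqref{dissipation} and \eqref{closed} to obtain
\begin{equation}\label{slope}
 \|\nabla E(x(t))\|\le C(1+t^{-1/2})\ \hbox{ for all }t>0,\ u_0\in\KK .
\end{equation}
By \eqref{Econt}, $E(\Psi_t(u_0))$ is therefore continuous on $\KK\times]0,\infty[$ in the uniform topology. This proves the last claim.

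Finally, let $u_j\to u_0$ strongly and $t_j\to0$. Then $\Psi_{t_j}(u_j)\to u_0$ uniformly and $\limsup E(\Psi_{t_j}(u_j))\le E(u_0)$. By lower semi-continuity the convergence is strong.
\end{proof}

\section{Asymptotics}\label{Asymptotics}

\begin{proof}[Proof of Theorems \ref{thm1.3}.i), ii) and \ref{thm1.2}.ii)]
Let $u$ be as in Proposition \ref{existence} and let $t_j\to\infty$. By Lemmas \ref{CL} and \ref{conservation}, a subsequence of $(x(t_j))$ converges to the inverse $x_\infty$ of a map $u_\infty\in\KK$. By \eqref{energyineq},
\begin{equation}\label{window}
 \int_{t_j-2}^{t_j}\|x_t\|\,dt\to0,\quad\hbox{hence}\quad\sup_{t_j-2\le t\le t_j}\|x(t)-x_\infty\|\to0 .
\end{equation}
Integrating \eqref{weakeq} over $[t_j-2,t_j]$ we obtain $D(x_\infty;\eta)=0$ for all $\eta$. By Lemma \ref{variation}, $u_\infty$ is a minimal disc. If $\Gamma$ is of class $C^1$, then \eqref{Econt} and \eqref{slope} give $E(u(t_j))\to E(u_\infty)$. The remaining claims are contained in Theorem \ref{semiflow}.
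\end{proof}

From now on let $\Gamma$ be smooth. By Hildebrandt's theorem \cite{Hildebrandt} every minimal disc is then smooth on $\bar B$. Let $u_*=\gamma\circ\theta_*$ be a minimal disc without boundary branch points, so that $\theta_*$ and its inverse $x_*$ are smooth diffeomorphisms. The linearization of $-F$ at $x_*$ is
\[
 L\xi(a)=\pv\int K(a,b)\,k(x_*(a)-x_*(b))\,(\xi(a)-\xi(b))\,db .
\]
Its kernel equals $q(a,b)k(a-b)$, where $q$ is smooth on the torus and $q(a,a)=x_*'(a)^{-2}$. Expanding $q$ at the diagonal, we see that
\begin{equation}\label{L}
 L=(x_*')^{-2}\Lambda+L_0,\quad\hbox{with $L_0$ bounded on every }H^s .
\end{equation}

\begin{lemma}\label{LS}
There are $\alpha_0\in[1/2,1[$ and $C>0$ such that $|E(x)-E(x_*)|^{\alpha_0}\le C\|F(x)\|_1$ whenever $\|x-x_*\|_2$ is sufficiently small.
\end{lemma}

\begin{proof}
We apply the \L ojasiewicz--Simon inequality in the form of Feehan--Maridakis \cite[Theorem 2]{FM} to the spaces $H^2\subset H^1\subset(H^2)^*$, embedded by the $L^2$-product. It yields the claim provided the $L^2$-gradient $-F$ is a real-analytic map from an $H^2$-neighborhood of the critical point $x_*$ to $H^1$, with derivative at $x_*$ Fredholm of index zero. The latter holds by \eqref{L}. To prove analyticity we show that $F$ extends holomorphically to complex $x$ with $\|x-x_*\|_2$ small.

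For $|h|\le\pi$ let
\[
 Q_h(a)=\frac{x(a)-x(a-h)}h=\int_0^1x'(a-sh)\,ds,\qquad K_h(a)=K(a,a-h).
\]
The functions $Q_h$ are bounded in the Banach algebra $H^1$, and $\mathrm{Re}\,Q_h\ge c$ and $|hQ_h|\le2\pi-c$ for some $c>0$. Write $\frac12\cot(z/2)=1/z+p(z)$, with $p$ holomorphic for $|z|<2\pi$, and use the identity
\[
 \frac1{Q_h}=\frac1{x'}-\frac{Q_h-x'}{(x')^2}+\frac{(Q_h-x')^2}{(x')^2Q_h}.
\]
Then
\[
\begin{split}
 \pi F(x)={}&-\frac1{(x')^2}\,\pv\int_{-\pi}^\pi Q_h\frac{dh}h+\int_{-\pi}^\pi\Big(\frac{(Q_h-x')^2}{(x')^2Q_h}+\frac{K_h-1}{Q_h}\Big)\frac{dh}h\\
 &+\int_{-\pi}^\pi K_h\,p(hQ_h)\,dh .
\end{split}
\]
The first integral is obtained from $x-\id$ by the Fourier multiplier $\int_{-\pi}^\pi(1-\cos lh)h^{-2}dh\le\pi|l|$, which is bounded from $H^2$ to $H^1$. For fixed $h$ the other integrands are holomorphic in $x$ with values in $H^1$. Since $\|Q_h-x'\|_{L^\infty}\le C|h|^{1/2}$, we have $\|(Q_h-x')^2\|_1\le C|h|^{1/2}$. Also $\|K_h-1\|_1\le Ch^2$. So these integrands are bounded in $H^1$ by $C|h|^{-1/2}$, uniformly in $x$, and their integrals are holomorphic.
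\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1.3}.iii) and \ref{thm1.2}.iii)]
By Lemma \ref{approx}, Theorem \ref{thm1.2}.i) and Theorem \ref{semiflow}, on bounded time intervals the weak solution $u$ is a uniform limit of smooth solutions which lie in a fixed set $\KK$. Proposition \ref{lipschitz} thus gives $|u_\phi|\le C(1+t^{-1/2})$.

Suppose $x(t_j)\to x_*$, with $\theta_*'\ge3m_0>0$. We apply Propositions \ref{lipschitz}, \ref{positivity} and \ref{smooth} to the approximating solutions and pass to the limit. This gives $\eps>0$ and constants $C_l$ with the following property: if $t\ge3$ and $\|x(s)-x_*\|\le2\eps$ for $t-2\le s\le t$, then
\begin{equation}\label{uniform}
 \rho(t)\ge m_0,\qquad\|\rho(t)\|_l\le C_l\ \hbox{ for all }l .
\end{equation}
At such times $x(t)-\id$ and $x_t=F(x)$ are bounded in every $H^l$. After decreasing $\eps$, by interpolation $x(t)$ lies in the neighborhood where Lemma \ref{LS} applies. Moreover, $\|F(x)\|_1\le C\|F(x)\|^{1-1/l}$ for each $l$.

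The function $e(t)=E(u(t))-E(u_*)$ decreases to zero. Choosing $l$ large, we find $\alpha<1$ such that $e^\alpha\le C\|x_t\|$ at all such times. By \eqref{energyid}, as long as $e>0$ we then have
\begin{equation}\label{length}
 -\frac d{dt}e^{1-\alpha}=(1-\alpha)e^{-\alpha}\|x_t\|^2\ge c\|x_t\| .
\end{equation}
If $e$ vanishes at some time, the solution is stationary from then on.

By \eqref{window} we can fix $j$ such that $\|x(t)-x_*\|<\eps$ on $[t_j-2,t_j]$ and $e(t_j)^{1-\alpha}<c\eps$. Then \eqref{length} shows that $\|x(t)-x_*\|$ never reaches $2\eps$ after time $t_j$, and that $\int_{t_j}^\infty\|x_t\|\,dt<\infty$. Hence $x(t)\to x_*$ in $L^2$. Since \eqref{uniform} holds for all $t\ge t_j$, the convergence is smooth.

Finally, let $\Gamma$ lie on the boundary of a strictly convex body, let $u_\infty$ be a minimal disc, and let $z_0\in\partial B$. A supporting hyperplane at $u_\infty(z_0)$ gives a linear function of $u_\infty$ which is harmonic, non-constant and maximal at $z_0$. By Hopf's lemma $\partial_ru_\infty(z_0)\ne0$, so $z_0$ is not a branch point.
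\end{proof}

\section{Morse theory}\label{Morse}
By Lemma \ref{conservation} and \eqref{dissipation}, the semi-flow $\Psi$ preserves each set $X_c\subset\KK(c,0)$. It lowers the energy of every point that it moves, and its rest points are the minimal discs.

\begin{proof}[Proof of Theorem \ref{thm1.4}.i)]
By Theorem \ref{semiflow} the map $\Psi_1$ is continuous from the uniform to the strong topology. In either topology the maps $\Psi_t$, $0\le t\le1$, form a homotopy from the identity to $\Psi_1$. So $\Psi_1$ is a homotopy inverse to the identity. If $u$ is a minimal disc of energy $c$, no other point of $X_c$ can flow to $u$, since it would have to lose energy. The same maps therefore give a homotopy equivalence of the pairs $(X_c,X_c\setminus\{u\})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.4}.ii)]
Let $N$ be the number of minimal discs in $X$, and fix $b<\infty$. We first show that for each $\eps>0$ there is $\kappa>0$ such that for all $u_0\in X_b$ and $t\ge0$
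\begin{equation}\label{drop}
 E(u_0)-E(u(t))\le\kappa\quad\Longrightarrow\quad\|x(t)-x(0)\|\le\eps .
\end{equation}
By compactness and \eqref{closed}, at almost all times when $x(t)$ is outside the $L^2$-balls of radius $\eps/(4N)$ around the minimal discs we have $\|x_t\|\ge c=c(\eps,b)>0$. By \eqref{dissipation} this part of the path has length at most $2\kappa/c$. At the remaining times the function $\|x(\cdot)-x(0)\|$ takes values in $N$ intervals of length $\eps/(2N)$. Its range therefore has measure at most $\eps/2+2\kappa/c$, and \eqref{drop} follows.

In particular, each orbit converges as $t\to\infty$, and $E$ is continuous along the closed orbit. For $e\ge\lim_{t\to\infty}E(\Psi_t(u))$ let $P(u,e)$ be the unique point of the closed orbit of $u$ with energy $\min\{e,E(u)\}$. We claim that $P$ is continuous in the strong topology. Let $(u_j,e_j)\to(u,e)$, and choose $t<\infty$ such that the energies of $\Psi_t(u)$ and $P(u,e)$ differ by less than $\kappa$. The same then holds for $\Psi_t(u_j)$ and $P(u_j,e_j)$ when $j$ is large. By \eqref{drop}, and since $\Psi_t(u_j)\to\Psi_t(u)$, the inverses of $P(u_j,e_j)$ and $P(u,e)$ have distance at most $3\eps$ for large $j$. Their energies converge by definition, which proves the claim.

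Let $c_1<\dots<c_l$ be the energies of the minimal discs, and let $Z_i$ be the set of those with energy $c_i$. Then $X_{c_1}=Z_1$. For $i>1$, every orbit starting in $X_{c_i}\setminus Z_i$ has limit energy at most $c_{i-1}$. Hence
\[
 (u,s)\mapsto P\big(u,(1-s)c_i+sc_{i-1}\big)
\]
is a deformation retraction of $X_{c_i}\setminus Z_i$ onto $X_{c_{i-1}}$. By excision,
\[
 H_q(X_{c_i},X_{c_{i-1}})\cong\bigoplus_{u\in Z_i}C_q(u).
\]
In the same way $X_{c_l}$ is a deformation retract of $X_b$ for every $b>c_l$.

On the other hand, the homotopy $\theta\mapsto(1-s)\theta+s\,\id$ preserves the conditions defining $X$. By Lemma \ref{approx} it contracts $X_{c_l}$ within $X_b$ for large $b$, in the uniform topology. By part i), $X_{c_l}$ thus has the homology of a point. The inequalities now follow as usual from the exact sequences of the filtration $(X_{c_i})$.
\end{proof}

For part iii) let $u_*\in X$ be non-degenerate of index $j$, with inverse $x_*$ and energy $c$. By \eqref{L} the symmetric operator $L$ has discrete spectrum, bounded from below, and smooth eigenfunctions. Split $L^2=V_-\oplus V_0\oplus V_+$ according to the sign of the eigenvalues. Then $\dim V_-=j$ and $V_0=\{\eta\circ x_*;\ \eta\in\mm\}$. For $0\le\kappa\le\delta$ consider the truncated second variation
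\[
 I_\kappa(\xi)=\int_\kappa^\pi\!\!\int_0^{2\pi}K\,k(\Delta x_*)(\Delta\xi)^2da\,dh .
\]
As $\kappa\downarrow0$ it increases to $I_0(\xi)$, which equals $\langle L\xi,\xi\rangle$ for $\xi\in H^{1/2}$ and $+\infty$ otherwise.

\begin{lemma}\label{truncated}
There are $\kappa,c_0>0$ such that $I_\kappa(\xi)\ge c_0\|\xi\|^2$ for all $\xi\in V_+$.
\end{lemma}

\begin{proof}
Otherwise there are $\kappa_i\to0$ and $\xi_i\in V_+$ with $\|\xi_i\|=1$ and $I_{\kappa_i}(\xi_i)\le1/i$. By \eqref{delta} the integrals $\int_{\kappa_i}^\delta\int(\Delta\xi_i)^2h^{-2}da\,dh$ are then bounded. For $R\ge2/\delta$ and $|l|\ge R$ we have $\int_{1/R}^{2/R}\sin^2(lh/2)h^{-2}dh\ge R/C$. Hence
\[
 \limsup_{i\to\infty}\sum_{|l|\ge R}|\hat\xi_i(l)|^2\le C/R,
\]
and a subsequence converges in $L^2$ to some $\xi\in V_+$ with $\|\xi\|=1$. For each $\kappa>0$ we obtain $I_\kappa(\xi)=\lim I_\kappa(\xi_i)\le0$. Thus $I_0(\xi)\le0$, which is impossible.
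\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.4}.iii)]
We work with inverses and the $L^2$-topology. Let $Y$ be the set of inverses of elements of $\CC(\Gamma)$ which lie in $x_*+V_-\oplus V_+$. The M\"obius group acts by $x\mapsto\Phi\circ x$ and preserves $E$. Each of the conditions $\Phi\circ x\in X$ and $\Phi\circ x\in Y$ consists of three equations. These are smooth in $\Phi$ and, together with their $\Phi$-derivatives, continuous in $x\in L^2$. At $(\id,x_*)$ the $\Phi$-derivative in both cases is equivalent to the Gram matrix of $1,\cos x_*,\sin x_*$, which is invertible. By the implicit function theorem, neighborhoods of $x_*$ in $X$ and in $Y$ are homeomorphic by a map preserving $E$. By excision, $C_q(u_*)\cong H_q(U,U\setminus\{x_*\})$, where for small $R>0$
\[
 U=\{x=x_*+\xi_-+\xi_+\in Y;\ \xi_\pm\in V_\pm,\ \|\xi_\pm\|<R,\ E(x)\le c\}.
\]

For small $R$ and $0<\|\xi_-\|<R$, the function $x_*+\xi_-$ is a smooth diffeomorphism with energy less than $c$. For $x\in U$ and $0\le s\le1$ let
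\[
 x_s=x_*+\xi_-+s\xi_+=(1-s)(x_*+\xi_-)+sx .
\]
This function is strictly increasing, and so it is the inverse of a continuous monotone parametrization. Being monotone and close in $L^2$ to the Lipschitz function $x_*$, it is uniformly close to $x_*$ when $R$ is small.

Split the integral \eqref{ah} for $E(x_s)$ at $h=\kappa$, with $\kappa$ as in Lemma \ref{truncated}. The part with $h<\kappa$ is convex in $s$, since there $K\ge0$. For small $R$ the part with $h\ge\kappa$ has second derivative at least $I_\kappa(\xi_+)-\frac{c_0}2\|\xi_+\|^2\ge\frac{c_0}2\|\xi_+\|^2$. So $s\mapsto E(x_s)$ is convex, and strictly convex if $\xi_+\ne0$. In particular, $x_s\in U$ for all $s$.

If $\xi_-=0$, then Lemma \ref{convex} gives $E(x_s)\ge c-Cs^2$. If also $\xi_+\ne0$, strict convexity would then force $E(x)>c$. Thus $\xi_-\ne0$ on $U\setminus\{x_*\}$. The homotopy $x_s$ therefore retracts the pair $(U,U\setminus\{x_*\})$ onto the pair formed by a ball in $x_*+V_-$ and the same ball with its center removed. The homology of this pair is $\mathbb F$ in degree $j$ and zero in all other degrees.
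\end{proof}

\end{document}
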